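\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{open}{Open Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\Abb}{\mathbb A}
\newcommand{\Hcal}{\mathcal H}
\newcommand{\Leb}{\mathcal L}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\hc}{\mathcal H^{n-1}_\infty}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\mres}{\,\llcorner\,}
\newcommand{\wsto}{\overset{*}{\rightharpoonup}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

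\title[Special functions of bounded $\A$-variation]{Special functions of bounded $\A$-variation:\\ compactness holds, rigidity fails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how much of the De Giorgi--Ambrosio theory of free discontinuities survives when the gradient is replaced by a first-order elliptic operator $\A$ with constant coefficients. We prove that the $SBV$ compactness theorem holds for $\A$ if and only if $\A$ is complex-elliptic. For all such operators we obtain a Sobolev inequality with a small exceptional set, and minimizers for a cohesive free discontinuity problem. The theory of brittle fracture does not survive. In every dimension $n\ge3$ there are complex-elliptic operators for which the area of the jump set is not lower semicontinuous, and for which piecewise rigidity and the Korn--Poincar\'e inequality for small jump sets are false. The reason is a Lusin-type theorem on $\R^3$: for these operators, the overdetermined system $\A u=f$ is solvable for arbitrary smooth $f$ outside a set of arbitrarily small two-dimensional Hausdorff content.
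\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A function of bounded variation is called \emph{special} if its derivative has no Cantor part. \textsc{De Giorgi \& Ambrosio}~\cite{DGA} introduced the resulting space $SBV$ to minimize energies that add a volume integral to a surface integral over an unknown discontinuity set. Linearized fracture mechanics poses the same problem with the symmetric gradient $E$ in place of the gradient $D$, and leads to the space $SBD$~\cite{ACD}. The model is the Griffith energy
\begin{equation}\label{eq:griffith}
\int_\Omega|\A^au|^2\,dx+\Hcal^{n-1}(J_u),
\end{equation}
where $\A$ is $D$ or $E$, $\A^au$ is the absolutely continuous density of $\A u$, and $J_u$ is the jump set. For these two operators the theory rests on four facts.
\begin{enumerate}[label=(\Roman*)]
\item \emph{Compactness.} If the energies and the total variations are bounded, then limits are again special, and the volume and jump parts converge separately. This is due to \textsc{Ambrosio}~\cite{Amb} for $D$ and to \textsc{Bellettini, Coscia \& Dal Maso}~\cite{BCD} for $E$.
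\item \emph{Lower semicontinuity.} Along such sequences, $\Hcal^{n-1}(J_u)$ is lower semicontinuous~\cite{Amb,BCD}.
\item \emph{Piecewise rigidity.} If $u$ is special, $\A^au=0$ and $\Hcal^{n-1}(J_u)<\infty$, then $u$ belongs to the null space of $\A$ on each piece of a Caccioppoli partition with interfaces in $J_u$. See \textsc{Chambolle, Giacomini \& Ponsiglione}~\cite{CGP}.
\item \emph{The Korn--Poincar\'e inequality.} Outside a set of volume $C\Hcal^{n-1}(J_u)$, the distance of $u$ from the null space is controlled by $\A^au$ alone. See \textsc{Chambolle, Conti \& Francfort}~\cite{CCF} and the refinement~\cite{CCS}.
\end{enumerate}

The purpose of this paper is to decide (I)--(IV) for the class of complex-elliptic operators. Let $n\ge2$, let $V,W$ be finite-dimensional Euclidean spaces, and let
\[
\A u=\sum_{i=1}^nA_i\partial_iu,\qquad \Abb(\xi)=\sum_{i=1}^n\xi_iA_i,\qquad A_i\in\mathrm{Lin}(V;W).
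\]

\begin{definition}
The operator $\A$ is \emph{elliptic} if $\Abb(\xi)$ is injective on $V$ for all $\xi\in\R^n\setminus\{0\}$. It is \emph{complex-elliptic} if $\Abb(\xi)$ is injective on $\C\otimes V$ for all $\xi\in\C^n\setminus\{0\}$.
\end{definition}

For an open set $\Omega\subset\R^n$, the space $BV^\A(\Omega)$ consists of those $u\in L^1(\Omega;V)$ for which $\A u$ is a finite measure, with norm $\|u\|_{L^1}+|\A u|(\Omega)$. When $\A$ is complex-elliptic, its basic structure is known. \textsc{Breit, Diening \& Gmeineder}~\cite{BDG} constructed traces, and \textsc{Gmeineder \& Rai\c{t}\u{a}}~\cite{GR1,GR2} proved the Sobolev embeddings. \textsc{Arroyo-Rabasa \& Skorobogatova}~\cite{AS} identified the jump part in the decomposition
\begin{equation}\label{eq:dec}
\A u=\A^au\,\Leb^n+\A^cu+\A^ju,\qquad \A^ju=\Abb(\nu_u)[u]\,\Hcal^{n-1}\mres J_u .
\end{equation}
Here $[u]=u^+-u^-$ is the difference of the one-sided approximate limits and $\nu_u$ is the normal. More recently, \textsc{Arroyo-Rabasa}~\cite{AR26} showed that $|\A u|\ll\Hcal^{n-1}$, and \textsc{Caroccia}~\cite{Car} showed that $u\in BV$ as soon as its approximate gradient is integrable.

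\begin{definition}
We write $SBV^\A(\Omega)$ for the set of $u\in BV^\A(\Omega)$ with $\A^cu=0$.
\end{definition}

The proofs of (I), (II) and (IV) for $E$ restrict $u$ to lines. Such slicing exists only for a proper subclass of the complex-elliptic operators~\cite{AR20}, which already excludes the deviatoric gradient $Eu-\frac1n(\operatorname{div}u)I$. We are not aware of a proof of (I) for any operator outside this subclass. We show that (I) characterizes complex-ellipticity, whereas (II), (III) and (IV) do not follow from it.

\section{Main results}

For $d>0$, the Hausdorff content $\Hcal^d_\infty(E)$ is the infimum of $\sum_ir_i^d$ over all countable covers of $E$ by open balls of radii $r_i$.

\subsection{Compactness}
Fix nondecreasing functions $\varphi,\vartheta:[0,\infty)\to[0,\infty)$ with
\[
\lim_{t\to\infty}\frac{\varphi(t)}t=\infty,\qquad \lim_{t\downarrow0}\frac{\vartheta(t)}t=\infty .
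\]
The choice $\varphi(t)=t^2$, $\vartheta=1$ corresponds to \eqref{eq:griffith}.

\begin{theorem}[Compactness in $SBV^\A$]\label{thm:cpt}
Let $\A$ be complex-elliptic, let $\Omega$ be bounded, and let $u_h\in SBV^\A(\Omega)$ satisfy
\[
\sup_h\Big\{\|u_h\|_{BV^\A(\Omega)}+\int_\Omega\varphi(|\A^au_h|)\,dx+\int_{J_{u_h}}\vartheta(|[u_h]|)\,d\Hcal^{n-1}\Big\}<\infty .
\]
Then a subsequence converges in $L^1_\loc(\Omega)$ to some $u\in SBV^\A(\Omega)$, and
\[
\A^au_h\rightharpoonup\A^au\ \text{ in }L^1(\Omega),\qquad \A^ju_h\wsto\A^ju .
\]
If $\A$ is elliptic but not complex-elliptic, this statement is false.
\end{theorem}

\subsection{A Sobolev inequality with an exceptional set}
The next result replaces (IV). The part of $\A u$ that lies on a set of small content, such as a small jump set, can be discounted by a power.

\begin{theorem}[Removal of small sets]\label{thm:rem}
Let $\A$ be complex-elliptic. There are $C,\alpha>0$ with the following property. Given $u\in BV^\A(\R^n)$, an open set $E$ with $\hc(E)<\infty$, and $K\ge1$, there are an open set $U\supset E$ and $v\in BV^\A(\R^n)$ such that $v=u$ a.e.\ outside $U$, $\hc(U)\le K\hc(E)$, and
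\begin{equation}\label{eq:rem}
\|v\|_{L^{n/(n-1)}}+|\A v|(\R^n)\le C|\A u|(\R^n\setminus E)+CK^{-\alpha}|\A u|(E).
\end{equation}
\end{theorem}

We shall see that the last term cannot be removed in general, and that no $\alpha>0$ works for all operators.

\subsection{Lower semicontinuity and existence}
Surface energies that are close enough to linear in the jump remain nondegenerate after relaxation.

\begin{theorem}[Cohesive surface energies]\label{thm:lsc}
Let $\A$ be complex-elliptic. There is $\gamma_0<1$ such that for every $\gamma\in[\gamma_0,1)$ there are $c>0$ and a Borel function $g$ on $V\times\mathbb S^{n-1}$ with
\[
c|a|^\gamma\le g(a,\nu)=g(-a,-\nu)\le|a|^\gamma
\]
for which $\Gcal(u):=\int_{J_u}g([u],\nu_u)\,d\Hcal^{n-1}$ is lower semicontinuous in the following sense. If $\Omega$ is bounded, $u_h,u\in SBV^\A(\Omega)$, $u_h\to u$ in $L^1_\loc$, and $(\A^au_h)$ is equi-integrable, then $\Gcal(u)\le\liminf_h\Gcal(u_h)$.
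\end{theorem}

The density $g$ is the relaxation of $|a|^\gamma$, given by the cell formula \eqref{eq:cell}.

\begin{corollary}[Existence]\label{cor:ex}
Let $\A$ and $\Gcal$ be as in Theorem~\ref{thm:lsc}. Let $\Omega_0\Subset\Omega$ be bounded open sets, $1<p<\infty$, and $w\in W^{1,p}(\Omega;V)$. Then
\[
\int_\Omega|\A^au|^p\,dx+\Gcal(u)+|\A^ju|(\Omega)
\]
attains its minimum among all $u\in SBV^\A(\Omega)$ with $u=w$ a.e.\ in $\Omega\setminus\Omega_0$.
\end{corollary}

\subsection{The failure of rigidity}
Let $V_s$ be the space of complex homogeneous polynomials of degree $s$ in $Z_1,Z_2$, regarded as a real Euclidean space. For $\xi\in\R^3$ put
\[
q_\xi=(\xi_1+i\xi_2)Z_1^2+2\xi_3Z_1Z_2-(\xi_1-i\xi_2)Z_2^2,
\]
and let $\A_s$ be the operator on $\R^3$ from $V_s$ to $V_{s+2}$ with symbol $\Abb_s(\xi)v=q_\xi v$. This is the classical twistor operator. For even $s$ it consists of two copies of the conformal Killing operator on trace-free symmetric tensors of rank $s/2$. In particular, $s=2$ gives the deviatoric gradient. Every $\A_s$ is complex-elliptic (Section~\ref{ss:alg}).

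\begin{theorem}[Solvability outside a set of small content]\label{thm:flex}
Let $\Omega\subset\R^3$ be open, $f\in C_c^\infty(\Omega;V_{s+2})$ and $\eps>0$.
\begin{enumerate}[label=(\roman*)]
\item Let $k\ge1$ be an integer and $d>1$. If $s\ge s_0(k,d)$, there is $u\in C^k_c(\Omega;V_s)$ with
\[
\|u\|_{L^1}\le\eps,\qquad \Hcal^d_\infty(\{\A_su\ne f\})\le\eps .
\]
\item Let $0<\beta<1$. If $s\ge s_0(\beta)$, there is a constant $C$ such that for every $T\ge1$ there are a compactly supported $u\in W^{1,1}(\Omega;V_s)$ and a countable union $\omega\Subset\Omega$ of open balls of radii $r_i$, with $\A_su=f$ a.e.\ outside $\omega$ and
\[
\|u\|_{L^1}\le\eps,\qquad \|u\|_{W^{1,1}}\le CT^{1-\beta},\qquad \sum_ir_i^2\le CT^{-\beta}.
\]
\end{enumerate}
\end{theorem}

No compatibility condition is imposed on $f$. Part (i) resembles the Lusin theorem for gradients of \textsc{Alberti}~\cite{Alb}. There the exceptional set has small volume, while here, for $d\le2$, it is missed by most lines in each direction.

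Let $\mathcal Z(\Omega)$ be the set of bounded functions in the classical space $SBV(\Omega;V_s)$ with $\A_s^au=0$, and put $S_\gamma(u)=\int_{J_u}(1+|[u]|^\gamma)\,d\Hcal^2$.

\begin{corollary}\label{cor:fail}
Let $0\le\gamma<1$ and let $s$ be sufficiently large, depending on $\gamma$.
\begin{enumerate}[label=(\alph*)]
\item If $\Omega\subset\R^3$ is bounded and open, every $w\in L^1(\Omega;V_s)$ is the $L^1$-limit of functions $u_h\in\mathcal Z(\Omega)$ with $S_\gamma(u_h)\to0$.
\item Let $Q=(-1,1)^3$, $a\in V_s\setminus\{0\}$ and $\eps>0$. There are $u_h\in\mathcal Z(Q)$, bounded in $L^\infty\cap BV$, such that
\[
S_\gamma(u_h)\le\eps,\qquad u_h=a\mathbf 1_{\{x_3>0\}}\ \text{ on }\{|x_3|>2/h\}.
\]
\end{enumerate}
Moreover, the supremum of the exponents $\alpha$ for which Theorem~\ref{thm:rem} holds for $\A_s$ tends to zero as $s\to\infty$.
\end{corollary}

By (a), the $L^1$-relaxation of the Griffith energy \eqref{eq:griffith} vanishes identically for $\A_s$. Thus the bound in $BV^\A$ cannot be dropped from Theorem~\ref{thm:cpt}, in contrast with the compactness theorems in $GSBV$ and $GSBD$~\cite{AFP,DM}.

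Part (b) disproves (II), and shows that no $\gamma<1$ works in Theorem~\ref{thm:lsc} for all operators. It disproves (IV), since no polynomial agrees with $u_h$ outside a small set. It also disproves (III): the union of the pieces carrying the zero polynomial would have perimeter at most $\eps$ in $Q$, and would separate the bottom of $Q$ from the top. Example~\ref{ex:n} transfers (b) to every $n\ge3$.

Our counterexamples need large $s$, and the constants $\alpha,\gamma_0$ are not explicit. The following case therefore remains undecided.

\begin{open}
Do (II)--(IV) hold for the deviatoric gradient in dimension $n\ge3$?
\end{open}

\subsection{Methods}
The positive results come from a single statement, Proposition~\ref{prop:nc}: measures $\A u_h$ that concentrate on sets of vanishing content have weak limit zero. When the direction of $\A u_h$ is almost constant, we prove this by projecting onto a hyperplane and using a weak-type estimate. That argument goes back to \textsc{De Philippis \& Rindler}~\cite{DPR} and to~\cite{ADHR}, where it is applied to blow-ups of one measure. For a sequence, the direction need not be almost constant at any fixed scale. We therefore use nested Whitney decompositions, and show that a failure of constancy costs a fixed fraction of the total variation at each level. Measuring constancy by the defect in the triangle inequality is an idea found in~\cite{ASW,Sto}. The passage to a lower semicontinuous density follows the usual blow-up and relaxation methods~\cite{FM,BFM}.

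The counterexample uses that, on powers of linear forms, $\A_s$ acts as a Cauchy--Riemann operator up to an error that vanishes as $s\to\infty$. The Cauchy--Riemann operator can concentrate mass on lines. The error is again a combination of such powers, so the concentration can be iterated.

\subsection{Structure of paper}
Section~\ref{s:pre} collects the preliminaries. Section~\ref{s:nc} proves the non-concentration statement and Theorem~\ref{thm:rem}. Theorems~\ref{thm:cpt} and~\ref{thm:lsc} are proved in Section~\ref{s:cpt}, and Theorem~\ref{thm:flex} in Section~\ref{s:flex}. Section~\ref{s:ex} contains examples. The appendix answers the two open problems on jump sets for elliptic operators posed in~\cite{AS}.

\section{Preliminaries}\label{s:pre}

In Sections~\ref{s:pre}--\ref{s:cpt}, $\A$ is complex-elliptic, $q=n/(n-1)$, and $C$ depends only on $\A$ unless we say otherwise.

\subsection{Hausdorff content}
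We write $tB$ for the ball concentric with $B$ and $t$ times as large. We use that $\hc(B_r)=r^{n-1}$, that $\hc\le C\Hcal^{n-1}$, and that $|E|\le C\hc(E)^q$. The projection of $E$ onto a hyperplane has measure at most $C\hc(E)$. Every set lies in open sets of almost the same content.

\subsection{Properties of complex-elliptic operators}
We need two known facts.
\begin{enumerate}[label=(F\arabic*)]
\item The null space $\Ncal$ of $\A$ is a finite-dimensional space of polynomials. For every ball $B$ and $u\in BV^\A(B)$ there is $p\in\Ncal$ with $\|u-p\|_{L^q(B)}\le C|\A u|(B)$. Bounded subsets of $BV^\A(B)$ are bounded in $L^q(B)$ and precompact in $L^1(B)$. For $u\in BV^\A(\R^n)$ one has $\|u\|_{L^q}\le C|\A u|(\R^n)$. See~\cite{BDG,GR1,GR2}.
\item The set $J_u$ is countably rectifiable~\cite{DN}. A function $u\in BV^\A$ has one-sided approximate limits $\Hcal^{n-1}$-a.e.\ on every countably rectifiable set. If a Borel set $\Gamma$ is $\sigma$-finite for $\Hcal^{n-1}$, then $\A u\mres\Gamma=\A^ju\mres\Gamma$.
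\end{enumerate}
For rectifiable $\Gamma$, (F2) is proved in~\cite{AS}. The general case follows from the Besicovitch--Federer theorem, because $|\A u|$ vanishes on sets of zero $(n-1)$-dimensional integral-geometric measure. This last fact is deduced in~\cite{AR26} from~\cite{ADHR} and the following lemma, whose proof we include.

\begin{lemma}[\cite{AR26}]\label{lem:H}
For every $P\in W\setminus\{0\}$ there is a hyperplane $H\subset\R^n$ such that $P\notin\im\Abb(\xi)$ for all $\xi\in H\setminus\{0\}$.
\end{lemma}

\begin{proof}
The complex tensors $v\otimes\xi$ with $\Abb(\xi)v=P$ form an affine algebraic set. It is bounded, because $|\Abb(\xi)v|\ge c|\xi||v|$, and hence finite. So $P\in\im\Abb(\xi)$ only for $\xi$ in finitely many real lines. Choose $H$ containing none of them.
\end{proof}

\subsection{Whitney families}
Every open set $U\ne\R^n$ has a \emph{Whitney family} $(B_i,\phi_i)$. The balls $B_i=B_{r_i}(x_i)$ have radii $r_i=\dist(x_i,\R^n\setminus U)/10$ and overlap at most $C_n$ times. The functions $\phi_i\in C_c^\infty(\frac12B_i;[0,1])$ satisfy $|\nabla\phi_i|\le C_n/r_i$ and $\sum_i\phi_i=\mathbf 1_U$. Note that $r_i^{n-1}\le\hc(U)$.

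\begin{lemma}[Enlargement]\label{lem:enl}
Let $E$ be open with $\hc(E)<\infty$, and let $0<\eps<1$. There is an open set $E^\eps\supset E$ with $\hc(E^\eps)\le C\eps^{-1}\hc(E)$ such that
\[
\hc(E\cap B_i)\le\eps r_i^{n-1}
\]
for every Whitney ball $B_i$ of $E^\eps$.
\end{lemma}

\begin{proof}
Assume $E\neq\emptyset$. Let $E^\eps$ be the union of all balls $B$, of radius $r$, with $\hc(E\cap B)>\eps(r/11)^{n-1}$. It contains $E$. Since $11B_i\not\subset E^\eps$, the last assertion holds.

Cover $E$ by balls $B_{\rho_m}(y_m)$ with $\sum\rho_m^{n-1}\le2\hc(E)$, and put $\lambda=\sum\rho_m^{n-1}\delta_{y_m}$. Let $B$ be one of the balls defining $E^\eps$. If $B$ meets some $B_{\rho_m}(y_m)$ with $\rho_m\ge r$, then $B\subset B_{3\rho_m}(y_m)$. Otherwise $\lambda(2B)\ge\hc(E\cap B)>\eps(r/11)^{n-1}$. By Vitali's lemma, the balls of the second kind have a union of content at most $C\lambda(\R^n)/\eps$.
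\end{proof}

\section{Proof of the removal theorem}\label{s:nc}

\subsection{A strict triangle inequality}
The point of the next lemma is the factor $1-\kappa$, together with an error that is small compared with $\kappa$.

\begin{lemma}\label{lem:strict}
For every $\eta>0$ there are $\kappa,\eps\in(0,1)$ with the following property. Let $u\in BV^\A(\R^n)$ and $\mu=\A u$. Let $E\ne\R^n$ be open, with Whitney family $(B_l,\phi_l)$, and put $s_l=\int\phi_l\,d\mu$. Let $B$ be a ball of radius $r$ with $\hc(E\cap B)\le\eps r^{n-1}$, and let $\chi\in C_c^\infty(\frac12B;[0,1])$ satisfy $|\nabla\chi|\le C_n/r$. Then
\begin{equation}\label{eq:strict}
\Big|\int\chi\,d\mu\Big|\le(1-\kappa)\sum_l\chi(x_l)|s_l|+\kappa\eta|\mu|(B)+2|\mu|(B\setminus E).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that \eqref{eq:strict} fails for $\kappa=1/h$ and $\eps=h^{-2(n-1)}$, for every $h\ge2$. We normalize so that $B$ is the unit ball and $|\mu|(B)=1$. All the data depend on $h$; we omit this index, and $o(1)$ refers to $h\to\infty$.

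\emph{Step 1. The vectors $s_l$ align.} Only indices $l$ for which $\frac12B_l$ meets $\frac12B$ play a role. For these, $E\cap B$ contains a ball of radius $\min\{r_l,1/2\}$. Hence $r_l\le h^{-2}$ and $B_l\subset E\cap B$. Put
\[
a_h=\Big|\int\chi\,d\mu\Big|,\qquad b_h=\sum_l\chi(x_l)|s_l|\le1,\qquad c_h=|\mu|(B\setminus E).
\]
The measures $\chi\mu$ and $\sum_l\chi(x_l)\phi_l\mu$ differ in total variation by at most $c_h+Ch^{-2}$. Together with the failure of \eqref{eq:strict}, this gives
\[
(1-h^{-1})b_h+\eta h^{-1}+2c_h<a_h\le b_h+c_h+Ch^{-2}.
\]
It follows that $c_h\to0$, $\liminf b_h\ge\eta$ and $b_h-a_h\to0$. Along a subsequence, $b_h\to a\ge\eta$ and $\sum_l\chi(x_l)s_l\to aP$ for a unit vector $P$. Let $Q$ be the orthogonal projection onto $P^\perp$. Since $|Qs|^2\le2|s|(|s|-P\cdot s)$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:align}
\sum_l\chi(x_l)|Qs_l|\to0,\qquad \sum_l\chi(x_l)\,P\cdot s_l\to a .
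\end{equation}
At the cost of an error $o(1)$ in total variation, we now keep only finitely many $l$.

\emph{Step 2. Projection.} Take $H$ from Lemma~\ref{lem:H}, and let $\pi$ be the orthogonal projection onto $H$. For $\xi\in H\setminus\{0\}$, let $e(\xi)\ne0$ be the projection of $P$ onto $(\im\Abb(\xi))^\perp$, and put $m=e/|e|^2$. This symbol is smooth and homogeneous of degree zero. Define the Calder\'on--Zygmund operator $T$ on $H$ by $\widehat{Tf}=m\cdot\hat f$. Since $m\cdot P=1$, we have $T(P\lambda)=\lambda$ for scalar functions $\lambda$.

By (F1) there is $p\in\Ncal$ such that
\[
\A(\chi(u-p))=\chi\mu+g,\qquad g=\Abb(\nabla\chi)(u-p),\qquad\|g\|_{L^q}\le C.
\]
For a measure $\sigma$, let $\Pi\sigma$ be the mollification of $\pi_\#\sigma$ at a scale smaller than $\min_lr_l/2$. The Fourier transform of $\Pi\A(\chi(u-p))$ at $\xi\in H$ lies in $\C\otimes\im\Abb(\xi)$. Therefore $T\Pi(\chi\mu+g)=0$.

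Put $D_l=\pi(B_l)$ and write
\[
\Pi(\chi(x_l)\phi_l\mu)=P\lambda_l+z_l+\chi(x_l)Qs_l\,\frac{\mathbf 1_{D_l}}{|D_l|},\qquad \lambda_l=P\cdot\Pi(\chi(x_l)\phi_l\mu).
\]
Both $\lambda_l$ and $z_l$ are supported in $D_l$, and $z_l$ has mean zero. Let $\lambda=\sum\lambda_l$, $z=\sum z_l$ and $G=-T\Pi g$. By Step~1 and \eqref{eq:align},
\begin{equation}\label{eq:G}
G=\lambda+Tz+TR,\qquad \|R\|_{L^1}\to0,\qquad\sum_l\|z_l\|_{L^1}\le2,\qquad\int\lambda\to a .
\end{equation}
Moreover, $G$ is bounded in $L^q(H)$.

\emph{Step 3. Conclusion.} We claim that $G\to0$ in measure. The function $\lambda$ is supported in $\bigcup D_l\subset\pi(E\cap B)$, whose measure tends to zero. The term $TR$ tends to zero in measure by the weak $(1,1)$ inequality. Fix $K\ge2$. The standard kernel estimate for functions of mean zero~\cite{Stein} and Vitali's lemma give
\[
\int_{H\setminus\bigcup KD_l}|Tz|\le\frac{C_P}K,\qquad \Big|\bigcup KD_l\Big|\le(3K)^{n-1}\Big|\bigcup D_l\Big|\to0 .
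\]
Since $K$ is arbitrary, the claim follows. By the $L^q$ bound, $G\to0$ in $L^1_\loc(H)$.

Test \eqref{eq:G} with $\psi\in C_c^\infty(H)$ equal to $1$ on $\pi(B)$. The function $T^*\psi$ is bounded and Lipschitz, so $|\int\psi\,Tz|\le C_{P,\psi}h^{-2}$ and $\int\psi\,TR\to0$. Hence $\int\lambda\to0$, which contradicts $a\ge\eta$.
\end{proof}

\subsection{Non-concentration}

\begin{proposition}\label{prop:nc}
Let $B$ be a ball and let $(u_h)$ be bounded in $BV^\A(B)$. Suppose that
\[
\A u_h=f_h\Leb^n+\sigma_h+\tau_h,
\]
where $(f_h)$ is equi-integrable, $|\tau_h|(B)\to0$, and $\sigma_h$ is concentrated on a set $E_h$ with $\hc(E_h)\to0$. Then $\sigma_h\to0$ in the sense of distributions on $B$.
\end{proposition}

\begin{proof}
Fix $\psi\in C_c^\infty(B)$ with $|\psi|\le1$. Multiply $u_h$ by a cut-off equal to $1$ on the support of $\psi$. By (F1), this adds to $\A u_h$ a term bounded in $L^q$, which we include in $f_h$. We may thus assume that $u_h\in BV^\A(\R^n)$, that $\mu_h=\A u_h$ has total variation at most $M$, and that $E_h$ is open.

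Fix $\eta>0$ and an integer $k$, and take $\kappa,\eps$ from Lemma~\ref{lem:strict}. Put $U_0=E_h$ and $U_{j+1}=U_j^\eps$ for $j<k$. Then $\hc(U_k)\to0$ as $h\to\infty$. In particular $|U_k|\to0$, so that
\begin{equation}\label{eq:small}
|\mu_h-\sigma_h|(U_k)\to0 .
\end{equation}
Let $(B_i^j,\phi^j_i)$ be a Whitney family of $U_j$, and put $I_j=\sum_i|\int\phi_i^j\,d\mu_h|$. Apply \eqref{eq:strict} with $E=U_j$, $B=B_i^{j+1}$ and $\chi=\phi_i^{j+1}$, and sum over $i$. Since $\sum_i\phi_i^{j+1}=1$ on $U_j$, we obtain
\[
I_{j+1}\le(1-\kappa)I_j+C\kappa\eta M+o(1).
\]
As $I_0\le M$, it follows that $I_k\le(1-\kappa)^kM+C\eta M+o(1)$. The Whitney radii of $U_k$ tend to zero uniformly. Hence, by \eqref{eq:small},
\[
\Big|\int\psi\,d\sigma_h\Big|=\Big|\int_{U_k}\psi\,d\mu_h\Big|+o(1)\le I_k+o(1).
\]
Let $h\to\infty$, then $k\to\infty$, and finally $\eta\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rem}}

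\begin{lemma}\label{lem:step}
There is $C_0\ge2$ with the following property. For $u\in BV^\A(\R^n)$ and an open set $E$ of finite content, there are an open set $U\supset E$ and $v\in BV^\A(\R^n)$ such that $v=u$ and $\A v=\A u$ outside $U$, and
\[
\hc(U)\le C_0\hc(E),\qquad |\A v|(U)\le\tfrac12|\A u|(E)+C_0|\A u|(U\setminus E).
\]
\end{lemma}

\begin{proof}
We first show that for each $\eta>0$ there is $\eps\in(0,1)$ such that
\begin{equation}\label{eq:poinc}
\min_{p\in\Ncal}\frac1r\|u-p\|_{L^1(B)}\le\eta|\A u|(B)+\eps^{-1}|\A u|(B\setminus E)
\end{equation}
whenever $B$ has radius $r$ and $\hc(E\cap B)\le\eps r^{n-1}$. If not, we find counterexamples $u_h,E_h$ on the unit ball with $\eps=1/h$ and $|\A u_h|(B)=1$. By (F1) the left-hand side is bounded, so $|\A u_h|(B\setminus E_h)\to0$. After subtracting elements of $\Ncal$ and passing to a subsequence, $u_h$ is bounded in $BV^\A(B)$ and converges in $L^1(B)$. By Proposition~\ref{prop:nc} the limit belongs to $\Ncal$. This is impossible, because the left-hand side of \eqref{eq:poinc} exceeds $\eta$.

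Now let $U=E^\eps$, with Whitney family $(B_i,\phi_i)$. Let $p_i$ attain the minimum in \eqref{eq:poinc} on $B_i$, and put
\[
v=u-\sum_i\phi_i(u-p_i).
\]
The series converges absolutely in $BV^\A(\R^n)$, and
\[
\A v=\A u\mres(\R^n\setminus U)-\sum_i\Abb(\nabla\phi_i)(u-p_i)\,\Leb^n .
\]
Therefore $|\A v|(U)\le C\eta|\A u|(U)+C\eps^{-1}|\A u|(U\setminus E)$. Choose $\eta$ with $C\eta\le1/2$.
\end{proof}

We iterate the lemma in a form that also covers several exceptional sets.

\begin{proposition}\label{prop:multi}
Let $u\in BV^\A(\R^n)$, and let $E_1,\dots,E_N$ be open sets of finite content. Let $\ell(x)$ be the largest $j$ with $x\in E_j$, and $\ell(x)=0$ if there is none. Then there are an open set $U\supset\bigcup E_j$ and $v\in BV^\A(\R^n)$ such that $v=u$ and $\A v=\A u$ outside $U$, and
\[
\hc(U)\le\sum_{j=1}^NC_0^j\,\hc(E_j),\qquad|\A v|(U)\le2C_0\int_U2^{-\ell}\,d|\A u| .
\]
\end{proposition}

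\begin{proof}
Start with $U_N=\emptyset$ and $v_N=u$. For $j=N,\dots,1$, apply Lemma~\ref{lem:step} to $v_j$ and $U_j\cup E_j$, and call the result $U_{j-1}$, $v_{j-1}$. Put $U=U_0$ and $v=v_0$. The content bound follows by induction. Since $\A v_j=\A u$ outside $U_j$,
\[
|\A v_{j-1}|(U_{j-1})\le\tfrac12|\A v_j|(U_j)+C_0|\A u|(U_{j-1}\setminus U_j).
\]
Hence $|\A v|(U)\le C_0\sum_j2^{1-j}|\A u|(U_{j-1}\setminus U_j)$. Finally, $\ell\le j$ outside $U_j$.
\end{proof}

To prove Theorem~\ref{thm:rem}, let $N$ be the largest integer with $C_0^N\le K$. If $N=0$, take $U=E$ and $v=u$. Otherwise apply Proposition~\ref{prop:multi} with $E_N=E$ and all other $E_j$ empty. This bounds $|\A v|(\R^n)$ with $\alpha=\log2/\log C_0$, and (F1) then bounds $\|v\|_{L^q}$. \qed

\section{Proofs of compactness and lower semicontinuity}\label{s:cpt}

\subsection{Proof of Theorem~\ref{thm:cpt}}
The converse assertion is Example~\ref{ex:CR}. For the direct one, we use (F1) and the Dunford--Pettis theorem. Along a subsequence, $u_h\to u\in BV^\A(\Omega)$ in $L^1_\loc$, $\A^au_h\rightharpoonup f$ in $L^1$, $\A^ju_h\wsto\sigma$, and
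\[
\lambda_h:=(1+\varphi(|\A^au_h|))\Leb^n+|\A u_h|+\vartheta(|[u_h]|)\Hcal^{n-1}\mres J_{u_h}\ \wsto\ \lambda .
\]
Then $\A u=f\Leb^n+\sigma$ and $|\sigma|\le\lambda$. The set
\[
\Theta=\Big\{x\in\Omega:\ \limsup_{r\downarrow0}r^{1-n}\lambda(B_r(x))>0\Big\}
\]
is $\sigma$-finite for $\Hcal^{n-1}$. We show that $\sigma$ is concentrated on $\Theta$. By (F2), this gives $f=\A^au$, $\sigma=\A^ju$ and $\A^cu=0$.

Let $x\notin\Theta$ be a Lebesgue point of $d\sigma/d\lambda$ with respect to $\lambda$. Since $\lambda\ge\Leb^n$, there are radii $r_i\to0$ with
\[
m_i:=\lambda(\overline{B}_{r_i}(x))\le C\lambda(B_{r_i/2}(x)).
\]
Fix $\psi\in C_c^\infty(B_1;[0,1])$ equal to $1$ on $B_{1/2}$, and put $\psi_i=\psi((\cdot-x)/r_i)$. Choose $h_i$ so that
\[
\lambda_{h_i}(B_{r_i}(x))\le2m_i,\qquad\Big|\int\psi_i\,d(\A^ju_{h_i}-\sigma)\Big|\le m_i/i .
\]
By (F1) there are $p_i\in\Ncal$ such that the functions
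\[
w_i(y)=r_i^{n-1}m_i^{-1}u_{h_i}(x+r_iy)-p_i(y)
\]
are bounded in $BV^\A(B_1)$.

We check the hypotheses of Proposition~\ref{prop:nc}. Since $r_i^n\le Cm_i$, for every Borel set $F\subset B_1$ and every large $L$ we have
\[
\int_F|\A^aw_i|\,dy\le CL|F|+2\sup_{t>L}\frac t{\varphi(t)} .
\]
So $(\A^aw_i)$ is equi-integrable. Since $x\notin\Theta$, we can choose $t_i\to0$ with $m_ir_i^{1-n}/\vartheta(t_i)\to0$. After rescaling, the jump points with $|[u_{h_i}]|>t_i$ form a set of $\Hcal^{n-1}$-measure at most $2m_ir_i^{1-n}/\vartheta(t_i)\to0$. The remaining part of $\A^jw_i$ has total variation at most $C\sup_{0<t\le t_i}t/\vartheta(t)\to0$.

The proposition now gives $\int\psi\,d\A^jw_i\to0$, that is, $\int\psi_i\,d\sigma=o(m_i)$. Since $\int\psi_i\,d\lambda\ge m_i/C$, we conclude that $\frac{d\sigma}{d\lambda}(x)=0$. \qed

\subsection{Proof of Theorem~\ref{thm:lsc}}
Put $\Lambda=4C_0^2$ and choose $\gamma_0\in[1/2,1)$ with $\Lambda^{1-\gamma_0}\le2$. Fix $\gamma\in[\gamma_0,1)$ and write
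\[
G(u;F)=\int_{J_u\cap F}|[u]|^\gamma\,d\Hcal^{n-1},\qquad u_{a,\nu}=a\mathbf 1_{\{x\cdot\nu>0\}} .
\]
We use the same notation for $\Gcal$, and omit $F$ when it is the whole domain. Let $\omega_{n-1}$ be the volume of the unit ball of $\R^{n-1}$. Define $g=\sup_{\delta>0}g_\delta$, where
\begin{multline}\label{eq:cell}
\omega_{n-1}\,g_\delta(a,\nu)=\inf\big\{G(w):\ w\in SBV^\A(B_1),\\ \|w-u_{a,\nu}\|_{L^1(B_1)}+\|\A^aw\|_{L^1(B_1)}<\delta\big\}.
\end{multline}
Each $g_\delta$ is upper semicontinuous and monotone in $\delta$, so $g$ is Borel. Clearly $g$ is positively $\gamma$-homogeneous in $a$, and $g(-a,-\nu)=g(a,\nu)\le|a|^\gamma$.

\emph{Step 1. Removing all jumps.} Let $u\in SBV^\A(\R^n)$ and $G(u)<\delta$. We claim that there are $U$ and $v\in BV^\A(\R^n)$, with $v=u$ outside $U$, such that
\begin{equation}\label{eq:trunc}
\hc(U)\le C\delta,\qquad|\A v-\A^au\,\Leb^n|(\R^n)\le C\int_U|\A^au|\,dx+C\delta .
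\end{equation}
Choose $N$ with $|\A^ju|(\{|[u]|>\Lambda^{N+1}\})\le\delta$. For $1\le i\le N$, choose an open set $E_i\supset\{|[u]|>\Lambda^i\}$ with $\hc(E_i)\le C\Lambda^{-i\gamma}\delta$, and apply Proposition~\ref{prop:multi}. The content bound follows from $\Lambda^\gamma\ge2C_0$. At a jump point with $|[u]|\le\Lambda^{N+1}$ we have $|[u]|\le\Lambda^{\ell+1}$, and hence
\[
2^{-\ell}|[u]|\le2^{-\ell}\Lambda^{(\ell+1)(1-\gamma)}|[u]|^\gamma\le2|[u]|^\gamma .
\]
Thus $\int2^{-\ell}\,d|\A^ju|\le C\delta$. Since $\ell=0$ outside $U$, \eqref{eq:trunc} follows.

\emph{Step 2. The lower bound on $g$.} Suppose that $\inf\{g(a,\nu):|a|=1\}=0$. Then there are $a\ne0$, $\nu$ and $w_h\in SBV^\A(B_1)$ with
\[
w_h\to u_{a,\nu}\ \text{ in }L^1,\qquad \|\A^aw_h\|_{L^1}\to0,\qquad G(w_h)\to0 .
\]
Fix $\zeta\in C_c^\infty(B_1;[0,1])$ with $\zeta(0)=1$. Apply Step~1 to $\zeta w_h$, with $\delta=\delta_h\to0$, to obtain $U_h$ and $v_h$. The functions $\A^a(\zeta w_h)$ converge in $L^1$ to $\Abb(\nabla\zeta)u_{a,\nu}$, and $|U_h|\to0$. By \eqref{eq:trunc}, $\A v_h\to\Abb(\nabla\zeta)u_{a,\nu}\Leb^n$ in total variation. Also $v_h\to\zeta u_{a,\nu}$ in measure, and $(v_h)$ is bounded in $L^q$ by (F1). Hence $\A(\zeta u_{a,\nu})$ is absolutely continuous. This means $\Abb(\nu)a=0$, contrary to ellipticity. So $g\ge c|a|^\gamma$.

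For the next two steps we recall the standard density facts~\cite{AFP}. At $\Hcal^{n-1}$-a.e.\ $x\in J_u$, with $a=[u](x)$ and $\nu=\nu_u(x)$, the functions $u_r(y)=u(x+ry)-u^-(x)$ converge to $u_{a,\nu}$ in $L^1(B_1)$. For a given $F\in L^1$, we also have $r^{1-n}\int_{B_r(x)}|F|\to0$. If $G(u)<\infty$, the $(n-1)$-dimensional densities of $G(u;\cdot)$ and $\Gcal(u;\cdot)$ at $x$ are $|a|^\gamma$ and $g(a,\nu)$.

\emph{Step 3. Comparison with $G$.} Let $w_h,u\in SBV^\A(\Omega)$, with $w_h\to u$ in $L^1_\loc$ and $(\A^aw_h)$ equi-integrable. We claim that
\begin{equation}\label{eq:lower}
\Gcal(u)\le\liminf_hG(w_h).
\end{equation}
Pass to a subsequence that attains the lower limit, assumed finite, and for which $G(w_h;\cdot)\wsto\lambda$ and $|\A^aw_h|\rightharpoonup F$ in $L^1$. Let $x$ be a point as above and let $\delta>0$. For small $r$ and then large $h$, the function $w_h(x+r\,\cdot)-u^-(x)$ is admissible in \eqref{eq:cell}. Therefore $\lambda(\overline B_r(x))\ge\omega_{n-1}r^{n-1}g_\delta(a,\nu)$. The density of $\lambda$ at $x$ is thus at least $g(a,\nu)$, and \eqref{eq:lower} follows.

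\emph{Step 4. Approximation.} Let $u\in SBV^\A(\Omega)$ with $G(u)<\infty$, and let $\delta>0$. We claim that there is $w\in SBV^\A(\Omega)$ with
\begin{equation}\label{eq:upper}
\|w-u\|_{L^1}+\|\A^aw-\A^au\|_{L^1}\le\delta,\qquad G(w)\le\Gcal(u)+\delta .
\end{equation}
Fix $\tau\in(0,1/2)$ and a cut-off $\zeta\in C_c^\infty(B_1;[0,1])$ equal to $1$ on $B_{1-\tau}$, with $|\nabla\zeta|\le2/\tau$. At a point $x$ as above, choose $w_0$ admissible for $g_{\tau^2|a|^\gamma}(a,\nu)$ with $G(w_0)\le\omega_{n-1}g(a,\nu)+\tau|a|^\gamma$. Put $w_r=\zeta w_0+(1-\zeta)u_r$. Then $[w_r]=\zeta[w_0]+(1-\zeta)[u_r]$. For all small $r$,
\begin{gather*}
G(w_r;B_1)\le G(w_0)+G(u_r;B_1\setminus B_{1-\tau})\le\Gcal(u_r;B_1)+C\tau G(u_r;B_1),\\
\|w_r-u_r\|_{L^1(B_1)}+\|\A^a(w_r-u_r)\|_{L^1(B_1)}\le C\tau G(u_r;B_1).
\end{gather*}
Scaling back, we obtain a modification of $u$, compactly supported in $B_r(x)$, whose errors are at most $C\tau G(u;B_r(x))$. By the Vitali--Besicovitch theorem, finitely many disjoint balls of this kind cover $\Omega$ up to a set of $G(u;\cdot)$-measure $\tau$. Modifying $u$ in these balls gives \eqref{eq:upper} when $\tau$ is small.

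\emph{Step 5. Conclusion.} Let $u_h\to u$ be as in the theorem. We may assume that $\Gcal(u_h)$ is bounded, so that $G(u_h)<\infty$ by Step~2. Apply \eqref{eq:upper} to $u_h$ with $\delta=1/h$, and apply \eqref{eq:lower} to the resulting sequence. \qed

\subsection{Proof of Corollary~\ref{cor:ex}}
Along a minimizing sequence, $|\A u_h|(\Omega)$ is bounded. So is $\|u_h\|_{L^1}$, by (F1) applied to $u_h-w$. Theorem~\ref{thm:cpt} applies with $\varphi(t)=t^p$ and $\vartheta(t)=t^\gamma$. The first and third terms of the energy are lower semicontinuous under the weak convergences it provides. The second is lower semicontinuous by Theorem~\ref{thm:lsc}. \qed

\section{Proofs of the results on the failure of rigidity}\label{s:flex}

Here $n=3$, $\A=\A_s$ and $m=s+2$. We call $X=\alpha_1Z_1+\alpha_2Z_2$ a \emph{unit form} if $|\alpha_1|^2+|\alpha_2|^2=1$. We then put $Y=-\bar\alpha_2Z_1+\bar\alpha_1Z_2$. The powers $X^m$ span $V_m$.

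\subsection{Algebraic properties}\label{ss:alg}
The map $\xi\mapsto q_\xi$ extends to a complex-linear isomorphism from $\C^3$ onto $V_2$. Let $\xi'+i\xi''\ne0$. An element of the kernel of the complexified symbol at this frequency is a pair $v',v''\in V_s$ with
\[
q_{\xi'}v'-q_{\xi''}v''=0,\qquad q_{\xi''}v'+q_{\xi'}v''=0 .
\]
The determinant of this system is $q_{\xi'+i\xi''}\,q_{\xi'-i\xi''}$, a nonzero polynomial. So $v'=v''=0$, and $\A_s$ is complex-elliptic.

The substitution $(Z_1,Z_2)\mapsto(X,Y)$ lies in $SU(2)$. It preserves the real space $\{q_\xi:\xi\in\R^3\}$ and the discriminant $|\xi|^2$, so it acts on $\xi$ orthogonally. Hence each unit form $X$ determines orthonormal coordinates $y$ on $\R^3$ in which, for complex-valued $g$,
\begin{equation}\label{eq:CR}
\A(gX^s)=(\bar\partial g)\,X^m+2(\partial_{y_3}g)\,X^{m-1}Y-(\partial g)\,X^{m-2}Y^2 .
\end{equation}
Here $\bar\partial=\partial_{y_1}+i\partial_{y_2}$ and $\partial=\partial_{y_1}-i\partial_{y_2}$. The last two terms are small in the following sense.

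\begin{lemma}\label{lem:coh}
Let $0<\beta<1$. For $w\in V_m$, let $N(w)$ be the infimum of $\sum_l|c_l|^\beta$ over all finite representations $w=\sum_lc_lX_l^m$ with unit forms $X_l$. Then, for $j=1,2$,
\[
N(X^{m-j}Y^j)\le C_\beta\,m^{-\beta/2}\log m .
\]
\end{lemma}

\begin{proof}
The function $N$ is subadditive and $\beta$-homogeneous. Put $e_j=\binom mjm^{-j/2}X^{m-j}Y^j$, with $e_j=0$ for $j>m$, and
\[
F(\zeta)=(X+\zeta m^{-1/2}Y)^m=\sum_j\zeta^je_j .
\]
For $|\zeta|\le1$ we have $N(F(\zeta))\le2$, because $(1+1/m)^{m/2}<2$. For $R>0$ and integers $0\le j<K$,
\[
\frac1K\sum_{\zeta^K=R^K}\zeta^{-j}F(\zeta)=e_j+\sum_{i\ge1}R^{iK}e_{j+iK}.
\]
Taking $R=1$ and $K=m+1$ gives $N(e_j)\le2(m+1)$ for all $j$. Now take $R=1/2$ and $K=3+\lceil\beta^{-1}\log_2(m+1)\rceil$. For $j=1,2$ we get
\[
N(e_j)\le8K+2(m+1)\sum_{i\ge1}(m+1)^{-i}\le8K+4 .
\]
Finally, $m^{j/2}\binom mj^{-1}\le Cm^{-1/2}$ for $j=1,2$.
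\end{proof}

\subsection{Splitting an atom}
Fix parameters
\begin{equation}\label{eq:par}
0<\beta<1,\qquad b>1+2\beta,\qquad J\in\mathbb N,\quad J\beta\ge3 .
\end{equation}
An \emph{atom} of radius $r$ and amplitude $A$ is a function $a\in C_c^\infty(B_r(x);\C)$ with $|D^ja|\le Ar^{-j}$ for $0\le j\le J$. Its \emph{cost} is $A^\beta r^b+Ar^4$.

We use the following observation repeatedly. Suppose that $|D^jf|\le A\rho^{-j}$ for $j\le J$. A partition of unity on a grid then splits $f$ into atoms of radius $\rho$ and amplitude $C_JA$. Their balls meet the support of $f$, and their number is at most $C\rho^{-3}$ times the volume of the $\rho$-neighborhood of the support.

\begin{lemma}\label{lem:atom}
There are $C_1$ and $s_0$, depending only on $\beta,b,J$, such that the following holds for $s\ge s_0$. Let $a$ be an atom on $B_1(0)$ with amplitude $1$, and let $X$ be a unit form. Then there is $g\in C_c^\infty(B_2;\C)$ with $\|g\|_{C^{J+1}}\le C_1$ and
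\[
aX^m-\A(gX^s)=\sum_ia_iX_i^m .
\]
The sum is finite, the $X_i$ are unit forms, and the $a_i$ are atoms with centers in $B_3$, radii at most $1/2$, and total cost at most $1/2$.
\end{lemma}

\begin{proof}
We choose parameters $\delta,L,\tau,s_0$ in this order. Each choice is independent of $a$ and $X$.

\emph{Step 1. Mollification.} Let $\rho\in C_c^\infty(B_1)$ be radial, with integral $1$ and vanishing moments of orders $1,\dots,J$. Put $\rho_\delta=\delta^{-3}\rho(\cdot/\delta)$, where $\delta\le1/2$. By Taylor's formula, $|D^j(a-\rho_\delta*a)|\le C\delta^{J-j}$ for $j\le J$. So $a-\rho_\delta*a$ is a sum of atoms of radius $\delta$, with total cost at most
\[
C\delta^{-3}(\delta^{J\beta+b}+\delta^{J+4})\le C\delta .
\]
Fix $\delta$ so that this is at most $1/8$.

\emph{Step 2. Discretization.} Partition $B_1$ into sets $S_1,\dots,S_L$, pick $x_l\in S_l$, and put $c_l=\int_{S_l}a$. The function
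\[
\rho_\delta*a-\sum_lc_l\,\rho_\delta(\cdot-x_l)
\]
has $C^J$ norm at most $C_\delta\max_l\operatorname{diam}S_l$. Fix the partition so fine that this function is a sum of atoms of radius $1/2$ with total cost at most $1/8$.

\emph{Step 3. Concentration on segments.} Use the coordinates of \eqref{eq:CR}, with $z=y_1+iy_2$. For $\tau\le1/2$ put
\[
\rho^\tau(z,y_3)=\tau^{-2}\rho_\delta(z/\tau,y_3).
\]
On each plane $\{y_3=\text{const}\}$, the function $\rho_\delta-\rho^\tau$ is radial and has integral zero. Its convolution in $z$ with $1/(2\pi z)$ is therefore
\[
g_0(z,y_3)=\frac1{2\pi z}\int_{|z'|<|z|}(\rho_\delta-\rho^\tau)(z',y_3)\,dz' .
\]
This function is smooth, is supported in $\overline B_\delta$, and satisfies $\bar\partial g_0=\rho_\delta-\rho^\tau$.

The function $\rho^\tau$ is supported within distance $\tau$ of a segment of length one, and $|D^j\rho^\tau|\le C_\delta\tau^{-2-j}$. So it is a sum of at most $C/\tau$ atoms of radius $\tau$ and amplitude $C_\delta\tau^{-2}$. Consequently $\sum_lc_l\rho^\tau(\cdot-x_l)$ is a sum of atoms with total cost at most
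\[
C_\delta L\,(\tau^{b-1-2\beta}+\tau).
\]
By \eqref{eq:par} we can fix $\tau$ so that this is at most $1/8$.

Put $g=\sum_lc_l\,g_0(\cdot-x_l)$. By Steps 1--3, $a-\bar\partial g$ is a sum of atoms with total cost at most $3/8$. Moreover $\|g\|_{C^{J+1}}\le C_1$, where $C_1$ does not depend on $s$.

\emph{Step 4. The remaining terms.} The functions $\partial_{y_3}g$ and $\partial g$ are sums of boundedly many atoms of radius $1/2$ and amplitude $CC_1$. Expand $X^{m-1}Y$ and $X^{m-2}Y^2$ by Lemma~\ref{lem:coh}. The last two terms in \eqref{eq:CR} become sums of terms $a_iX_i^m$ whose total cost tends to zero as $m\to\infty$. Fix $s_0$ so that this cost is at most $1/8$ for $s\ge s_0$.
\end{proof}

Now rescale the lemma to an atom with center $x$, radius $r$ and amplitude $A$. We call the $a_i$ its \emph{children} and $g$ its \emph{corrector}. Then
\begin{equation}\label{eq:scaled}
|D^jg|\le C_1Ar^{1-j},\qquad \sum_iA_i^\beta r_i^b\le\tfrac12A^\beta r^b,\qquad \sum_iA_ir_i^4\le\tfrac12Ar^4 .
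\end{equation}
All descendants and all their correctors are supported in $B_{8r}(x)$.

\subsection{Proof of Theorem~\ref{thm:flex}}
We choose an exponent $\lambda$ and put $b=d-\lambda\beta$.
\begin{itemize}
\item In case (i), let $\lambda=k+d$. Take $\beta$ so small that $b>1+2\beta$, and take $J\ge k$.
\item In case (ii), let $d=2$ and $\lambda=-1$. Then $b=2+\beta>1+2\beta$.
\end{itemize}
In both cases let $J\beta\ge3$, and let $s\ge s_0$ as in Lemma~\ref{lem:atom}. The \emph{height} of an atom is $H=Ar^{-\lambda}$, so that $A^\beta r^b=H^\beta r^d$.

Write $f$ as a finite sum of terms $aX^m$, where the atoms $a$ have a common small radius $r_0\le1$. This takes $O(r_0^{-3})$ atoms of bounded amplitude, so $\sum Ar^4\le C_fr_0$. Let $\Sigma=\sum H^\beta r^d$ over these atoms, which form generation zero.

Fix $T\ge1$. Call an atom \emph{stopped} if $H>T$, and \emph{active} otherwise. Generation $i+1$ consists of the children of the active atoms of generation $i$. By \eqref{eq:scaled},
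\begin{equation}\label{eq:gen}
\sum_{\text{generation }i}H^\beta r^d\le2^{-i}\Sigma,\qquad \sum_{\text{generation }i}Ar^4\le2^{-i}C_fr_0 .
\end{equation}
Let $\omega$ be the union of the balls of all stopped atoms. Let $u$ be the sum of the functions $gX^s$ over all active atoms. By \eqref{eq:gen},
\[
\sum_{\text{stopped}}r^d\le2\Sigma T^{-\beta},\qquad \|u\|_{L^1}\le C\sum Ar^4\le CC_fr_0 .
\]
Fix $r_0$, independently of $T$, so small that $\|u\|_{L^1}\le\eps$ and that all the supports lie in a compact subset of $\Omega$.

For an active atom, $Hr^d\le T^{1-\beta}H^\beta r^d$. Moreover, since $r\le1$,
\begin{align*}
\|g\|_{C^k}+\|a\|_{L^\infty}&\le CAr^{-k}=CHr^d&&\text{in case (i)},\\
\|g\|_{W^{1,1}}+\|a\|_{L^1}&\le CAr^3=CHr^2&&\text{in case (ii)}.
\end{align*}
By \eqref{eq:gen}, the series for $u$ converges absolutely in $C^k$ in case (i) and in $W^{1,1}$ in case (ii). Its norm is at most $C\Sigma T^{1-\beta}$.

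Let $u_i$ be the partial sum over the generations before the $i$th. Outside $\omega$, the function $f-\A u_i$ equals the sum of $aX^m$ over the active atoms of generation $i$. This sum tends to zero, uniformly in case (i) and in $L^1$ in case (ii). Hence $\A u=f$ outside $\omega$. This proves (ii), and (i) follows by taking $T$ large. \qed

\subsection{Proof of Corollary~\ref{cor:fail}}
Fix $\beta\in(\gamma,1)$ and let $u,\omega$ be given by Theorem~\ref{thm:flex}(ii). Constants may now depend on the data, but not on $T$. By the coarea formula there is $t\in(T,2T)$ such that $\{|u|>t\}$ has perimeter at most $CT^{-\beta}$. So the set $\omega'=\omega\cup\{|u|>t\}\Subset\Omega$ has perimeter at most $CT^{-\beta}$, and $|\omega'|\to0$ as $T\to\infty$.

(a) By density we may assume $w\in C_c^\infty(\Omega;V_s)$. Take $f=\A w$ and put
\[
\tilde u=(w-u)\mathbf 1_{\Omega\setminus\omega'} .
\]
This function is bounded by $CT$. It is the product of a bounded Sobolev function and the indicator of a set of finite perimeter, so it lies in $SBV$ and jumps only on the reduced boundary of $\omega'$. Furthermore $\A^a\tilde u=0$, and
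\[
S_\gamma(\tilde u)\le CT^{\gamma-\beta},\qquad\|\tilde u-w\|_{L^1}\le\eps+\|w\|_{L^\infty}|\omega'| .
\]
Let $T\to\infty$ and then $\eps\to0$.

(b) Let $w(x)=\zeta(x_3)a$, where $\zeta$ is smooth, vanishes for $x_3\le0$ and equals $1$ for $x_3\ge1$. Let $\theta\in C_c^\infty((-1,1)^2)$ have integer translates that sum to $1$. Take $\Omega=(-2,2)^3$ and $f=\theta(x_1,x_2)\A w$. With $z$ ranging over $\mathbb Z^2\times\{0\}$, put
\[
\tilde u=\Big(w-\sum_zu(\cdot-z)\Big)\mathbf 1_{\R^3\setminus\bigcup_z(\omega'+z)} .
\]
The translates of $\Omega$ have bounded overlap. As in (a), $\tilde u$ is bounded by $CT$, lies locally in $SBV$, and satisfies $\A^a\tilde u=0$. It is periodic in $x_1,x_2$, with surface energy at most $CT^{\gamma-\beta}$ per period, and it equals $w$ for $|x_3|>2$. Fix $T$ large. Then $u_h(x)=\tilde u(hx)$ has all the required properties on $Q$.

For the last assertion, let $\beta\in(0,1)$ and $s\ge s_0(\beta)$. Take $w\in C_c^\infty(\R^3;V_s)$ equal to a constant $a\ne0$ on $B_2$. Apply Theorem~\ref{thm:flex}(ii) with $f=\A w$ and $\Omega=\R^3\setminus\overline B_1$. Then $w-u=a$ on $B_1$, and $\A(w-u)$ is concentrated on $\omega$, with mass at most $CT^{1-\beta}$.

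Suppose that Theorem~\ref{thm:rem} holds with exponent $\alpha$. Apply it to $w-u$ with $E=\omega$ and $K=cT^\beta$, where $c$ is so small that $|U|\le|B_1|/2$. Then $v=a$ on half of $B_1$, and \eqref{eq:rem} gives $1\le CT^{1-\beta-\alpha\beta}$ for all large $T$. Hence $\alpha\le(1-\beta)/\beta$, which tends to zero as $\beta\to1$. \qed

\section{Examples}\label{s:ex}

\begin{example}[Necessity of complex-ellipticity]\label{ex:CR}
Let $\A$ be elliptic, and let $\Abb(\xi)v=0$ for some nonzero complex $\xi$ and $v$. By ellipticity, the real and imaginary parts of $\xi$ are independent. After a linear change of variables, $\xi=e_1+ie_2$. Then $A_2v=iA_1v$ and $A_1v\ne0$. Multiplying $v$ by a scalar, we may assume that $P=\operatorname{Re}(A_1v)\ne0$.

Put $z=x_1+ix_2$. On the square $(-1,1)^2$, let $F_h=\frac12(\bar z-1/z)$ where $h^{-2}<|z|<1$, and $F_h=0$ elsewhere. Extend $F_h$ periodically. It is continuous across $|z|=1$, and $(\partial_1+i\partial_2)F_h=1$ in the annulus. On a cube, the functions
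\[
u_h(x)=h^{-1}\operatorname{Re}(F_h(hz)v)
\]
tend to zero in $L^1$. Their jumps have size at most $Ch$ and occupy an area at most $C/h$. The densities $\A^au_h$ are bounded and converge weakly to $\frac\pi4P\ne0$. So the hypotheses of Theorem~\ref{thm:cpt} hold with $\varphi(t)=t^2$ and $\vartheta=1$, and its conclusion fails.
\end{example}

\begin{example}[Higher dimensions]\label{ex:n}
For $n>3$, the operator $u\mapsto(\A_su,\partial_4u,\dots,\partial_nu)$ is complex-elliptic. Regard the functions of Corollary~\ref{cor:fail}(b) as independent of $x_4,\dots,x_n$. They show that (II), (III) and (IV) fail for this operator on $(-1,1)^n$.
\end{example}

\begin{example}[Cauchy products]
The Cauchy product operator of~\cite{AS}, taken with complex values, has symbol $v\mapsto(\xi_1Z_1^2+\xi_2Z_1Z_2+\xi_3Z_2^2)v$. It differs from $\A_s$ only by a complex linear change of the variable $\xi$. Evaluating the polynomials at $Z=(1,0)$ shows that it controls $\partial_1$ of one component of $u$. Integration along lines then shows that Theorem~\ref{thm:flex}(i) with $d=2$ is false for it. So the phenomenon depends on the position of $\R^3$ in $\C^3$, which complex-ellipticity does not detect.
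\end{example}

\appendix
\section{The jump part for elliptic operators}

For first-order elliptic operators, the formula for $\A^ju$ in \eqref{eq:dec} is proved in~\cite{AS} on the subset $G_u\subset J_u$ where $|\A u|$ has finite upper $(n-1)$-density. That paper asks whether $|\A u|(J_u\setminus G_u)=0$. It also asks whether, for elliptic operators of higher order, the jump sets of the lower derivatives are $|\A u|$-negligible. Both answers are positive.

\begin{proposition}
Let $\A$ be homogeneous and elliptic of order $k\ge1$, and let $u\in BV^\A(\Omega)$. Then $|\A u|$ has finite upper $(n-1)$-density at $|\A u|$-a.e.\ point of $J_{\nabla^{k-1}u}$. Moreover, $|\A u|(J_{\nabla^ju})=0$ for $0\le j\le k-2$.
\end{proposition}

\begin{proof}
Let $j\le k-1$, and let $x\in J_{\nabla^ju}$ be a Lebesgue point, with respect to $|\A u|$, of the polar $P=d\A u/d|\A u|$. Put $u_r=r^{-j}u(x+r\,\cdot)$. By the definition of a jump point, $\nabla^ju_r$ converges in $L^1_\loc$ to a two-valued function. This limit is a $j$th gradient, so it equals
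\[
\nabla^j\Big(p+\frac{a}{j!}(y\cdot\nu)_+^j\Big),\qquad a\ne0,
\]
with a polynomial $p$ of degree at most $j$. Hence $\A u_r\to\Abb(\nu)a\,\delta^{(k-j-1)}(y\cdot\nu)$ in distributions, where $\delta$ is the Dirac mass on $\R$.

Let $\psi\in C_c^\infty(B_2)$ be radial, nonincreasing and equal to $1$ on $B_1$. For small $r$ and all $t\le2$ we have $P(x)\cdot\A u_r(B_t)\ge\frac12|\A u_r|(B_t)$. Integrating over the level sets of $\psi$ gives
\[
|\A u_r|(B_1)\le2\Big|\int\psi\,d\A u_r\Big|,
\]
and the right-hand side stays bounded as $r\to0$. For $j=k-1$ this is the density bound. For $j\le k-2$ it would make the limit of $\A u_r$ a measure on $B_1$, which it is not. So no such point $x$ exists in that case.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alb} G. Alberti, \emph{A Lusin type theorem for gradients}, J. Funct. Anal. 100 (1991), 110--118.

\bibitem{Amb} L. Ambrosio, \emph{A compactness theorem for a new class of functions of bounded variation}, Boll. Un. Mat. Ital. B (7) 3 (1989), 857--881.

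\bibitem{ACD} L. Ambrosio, A. Coscia and G. Dal Maso, \emph{Fine properties of functions with bounded deformation}, Arch. Ration. Mech. Anal. 139 (1997), 201--238.

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{AR20} A. Arroyo-Rabasa, \emph{Slicing and fine properties for functions with bounded $\A$-variation}, arXiv:2009.13513.

\bibitem{AR26} A. Arroyo-Rabasa, \emph{Complex-ellipticity, dimensional estimates and plane wave rigidity in $BV^{\mathbb A}$}, arXiv:2606.12061.

\bibitem{ADHR} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch and F. Rindler, \emph{Dimensional estimates and rectifiability for measures satisfying linear PDE constraints}, Geom. Funct. Anal. 29 (2019), 639--658.

\bibitem{AS} A. Arroyo-Rabasa and A. Skorobogatova, \emph{A look into some of the fine properties of functions with bounded $\A$-variation}, ESAIM Control Optim. Calc. Var. 31 (2025), Paper No. 50.

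\bibitem{ASW} R. Ayoush, D. Stolyarov and M. Wojciechowski, \emph{Sobolev martingales}, Rev. Mat. Iberoam. 37 (2021).

\bibitem{BCD} G. Bellettini, A. Coscia and G. Dal Maso, \emph{Compactness and lower semicontinuity properties in $SBD(\Omega)$}, Math. Z. 228 (1998), 337--351.

\bibitem{BFM} G. Bouchitt\'e, I. Fonseca and L. Mascarenhas, \emph{A global method for relaxation}, Arch. Ration. Mech. Anal. 145 (1998), 51--98.

\bibitem{BDG} D. Breit, L. Diening and F. Gmeineder, \emph{On the trace operator for functions of bounded $\mathbb A$-variation}, Anal. PDE 13 (2020), 559--594.

\bibitem{CCS} F. Cagnetti, A. Chambolle and L. Scardia, \emph{Korn and Poincar\'e--Korn inequalities for functions with a small jump set}, Math. Ann. 383 (2022), 1179--1216.

\bibitem{Car} M. Caroccia, \emph{From $BV^\A$ to $BV$: an endpoint Korn estimate}, arXiv:2609.13103.

\bibitem{CCF} A. Chambolle, S. Conti and G. Francfort, \emph{Korn--Poincar\'e inequalities for functions with a small jump set}, Indiana Univ. Math. J. 65 (2016), 1373--1399.

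\bibitem{CGP} A. Chambolle, A. Giacomini and M. Ponsiglione, \emph{Piecewise rigidity}, J. Funct. Anal. 244 (2007), 134--153.

\bibitem{DM} G. Dal Maso, \emph{Generalised functions of bounded deformation}, J. Eur. Math. Soc. 15 (2013), 1943--1997.

\bibitem{DGA} E. De Giorgi and L. Ambrosio, \emph{Un nuovo tipo di funzionale del calcolo delle variazioni}, Atti Accad. Naz. Lincei Rend. Cl. Sci. Fis. Mat. Natur. (8) 82 (1988), 199--210.

\bibitem{DN} G. Del Nin, \emph{Rectifiability of the jump set of locally integrable functions}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 22 (2021).

\bibitem{DPR} G. De Philippis and F. Rindler, \emph{On the structure of $\A$-free measures and applications}, Ann. of Math. (2) 184 (2016), 1017--1039.

\bibitem{FM} I. Fonseca and S. M\"uller, \emph{Quasi-convex integrands and lower semicontinuity in $L^1$}, SIAM J. Math. Anal. 23 (1992), 1081--1098.

\bibitem{GR1} F. Gmeineder and B. Rai\c{t}\u{a}, \emph{Embeddings for $\mathbb A$-weakly differentiable functions on domains}, J. Funct. Anal. 277 (2019), 108278.

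\bibitem{GR2} F. Gmeineder and B. Rai\c{t}\u{a}, \emph{On critical $L^p$-differentiability of $BD$-maps}, Rev. Mat. Iberoam. 35 (2019), 2071--2078.

\bibitem{Stein} E. M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.

\bibitem{Sto} D. Stolyarov, \emph{Hardy--Littlewood--Sobolev inequality for $p=1$}, Sb. Math. 213 (2022).

\end{thebibliography}

\end{document}
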